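\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\zed}{{\mathbb Z}}
\newcommand{\pf}{\noindent\textbf{Proof:} }
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Dist}{Dist}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\gr}{gr}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\sh}{^{\sharp}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
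\begin{document}

\title{Bounding homomorphisms and extensions between Weyl modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the $\Hom$-spaces between Weyl modules for a reductive group
in characteristic $p$ have dimension bounded by an explicit constant
depending only on the root system. More generally we bound the
$\Ext^i$-spaces, independently of $p$ and of the weights, by an
exponential function of $i$; this order of growth is best possible. We
also show that the bound of one, which holds for $\SL_3(k)$, fails in
every characteristic in type $G_2$ and in all irreducible types of rank
at least three. As a corollary we bound the $\Hom$-spaces between Specht
modules in odd characteristic in terms of the number of parts of the
labelling partitions.
\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a connected reductive group over an algebraically closed field
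$k$ of characteristic $p>0$, and write $\Delta(\lambda)$ for the Weyl
module of highest weight $\lambda$. The characters of these modules do
not depend on $p$, but their structure does, and it becomes more
complicated as $\lambda$ acquires more $p$-adic digits. Already for
$\SL_2$ there is no bound on their lengths. It is natural to ask whether
the spaces $\Hom_G(\Delta(\lambda),\Delta(\mu))$ nevertheless stay small.

Families of non-zero homomorphisms were found by Carter and Lusztig
\cite{CL}, Carter and Payne \cite{CPay} and Franklin \cite{Fr}, but upper
bounds valid for all weights have been confined to very small rank. The
$\Hom$-spaces are at most one-dimensional for $\SL_2$ (see \cite{CE}). Cox
and Parker \cite{CP} proved the same for $\SL_3$ when $p\geq3$, and
determined the non-zero spaces; Maliakas and Stergiopoulou \cite{MS} have
recently done this for $p=2$. On the other hand Dodge \cite{Do} and Lyle
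\cite{Ly} found $\Hom$-spaces of arbitrarily large dimension for general
linear groups of increasing rank. Lyle's examples begin with a space of
dimension at least two for $\GL_5$.

For higher extensions the known bounds are for groups of semisimple rank
one, where the dimension of $\Ext^i_G(\Delta(\lambda),\Delta(\mu))$ is
bounded for fixed $i$ and $p$, but can grow exponentially with $i$
\cite{EHP,BLM}. Erdmann, Hannabuss and Parker \cite{EHP} ask whether there
is such a bound for other groups. The analogous question for simple
modules has a negative answer: although $\Ext^1$ is bounded in terms of
the root system (see Parshall and Scott \cite{PS}), Stewart \cite{St} has
shown that $\Ext^2$ is unbounded for $\SL_2$.

In this paper we will answer the question of Erdmann, Hannabuss and Parker
for every reductive group, uniformly in the characteristic. We show
(Theorem \ref{main}) that there is an explicit constant $c$, depending only
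on the root system, such that
$$\dim\Ext^i_G(\Delta(\lambda),\Delta(\mu))\leq c^{\,i+1}$$
for all $p$, all $i\geq0$ and all dominant $\lambda$ and $\mu$. The case
$i=0$ extends the boundedness in the theorem of Cox and Parker to all
types. We also show (Theorem \ref{sharp}) that their bound of one cannot
be kept. It fails for every $p$, already for $\SL_4$, and indeed for every
irreducible root system other than $A_1$, $A_2$ and possibly $B_2$. We do
not decide the case $B_2$, and we do not attempt to list the non-zero
spaces.

Sections \ref{prelim} and \ref{local} turn the problem into one about the
homology of Frobenius kernels, and introduce some modules attached to the
torus-fixed points of the flag variety. In Section \ref{strategy} we state
the main results precisely and outline the argument.

The proof rests on two estimates. The first, in Section \ref{descent},
compares consecutive Frobenius kernels. The second, in Section
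\ref{fixed}, compares different fixed points, using local cohomology along
cells as in Kempf's work on the Grothendieck--Cousin complex \cite{Ke}.
In Section \ref{dims} we combine them in an induction.

Section \ref{examples} can be read independently, and contains the
constructions of large $\Hom$-spaces. Finally, in Section \ref{sym} we
transfer our results to the symmetric group.

\section{Preliminaries}\label{prelim}

Our general reference is \cite{Ja}. Fix a maximal torus $T$, with
character group $X(T)$, root system $R\neq\emptyset$, positive roots
$R^+$, dominant weights $X^+$ and Weyl group $W$. Let $B=TU$ and
$B^+=TU^+$ be the negative and positive Borel subgroups, and let $\rho$
and $\rho^\vee$ be the half-sums of the positive roots and coroots. Put
$N=|R^+|$, and let $h$ be the largest Coxeter number of a component of
$R$. The height of a weight is $\hgt\chi=\langle\chi,\rho^\vee\rangle$, so
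that $1\leq\hgt\alpha\leq h-1$ for $\alpha\in R^+$.

The contravariant dual of $\Delta(\mu)$ is
$\nabla(\mu)=H^0(G/B,\cL(\mu))$. For $\lambda,\mu\in X^+$, duality and
Kempf's vanishing theorem \cite[II, Chapter 4]{Ja} give
\begin{equation}\label{toU}
\Ext^i_G(\Delta(\lambda),\Delta(\mu))\cong
\Ext^i_B(\nabla(\mu),k_\lambda)\cong H^i(U,\nabla(\mu)^*)_{-\lambda}.
\end{equation}
This vanishes unless $\mu-\lambda\in\zed R$, and is then unchanged on
passing to the simply connected cover of the derived group. So from now on
\emph{$G$ is semisimple and simply connected}.

We grade $T$-modules by placing the weight $\chi$ in degree $-\hgt\chi$.
For a graded space $M$ we write $M_n$ for the part of degree $n$. We write
$M\langle a\rangle$ for $M$ with all degrees increased by $a$, and
$M^{[r]}$ for $M$ with all degrees multiplied by $p^r$. The notation
$M\preceq M'$ means that $\dim M_n\leq\dim M'_n$ for all $n$.

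The algebra $\Dist(U)$ has a basis of ordered monomials
$\prod_{\alpha\in R^+}f_\alpha^{(n_\alpha)}$, where $f_\alpha$ has degree
$\hgt\alpha$. Those with all $n_\alpha<p^r$ span the algebra
$D_r=\Dist(U_r)$ of the $r$th Frobenius kernel, and $D_0=k$. For a graded
$D_r$-module $M$, or a bounded complex of these, put
$$H_i(U_r,M)=\Tor_i^{D_r}(k,M).$$
We regard a cochain complex as a chain complex in the usual way, so a
module $M$ placed in cohomological degree $c$ has $i$th homology
$H_{i+c}(U_r,M)$.

\begin{lemma}\label{reduce}
If $\mu\in X^+$ and $p^r>n\geq0$ then
$$\sum_{\lambda\in X^+,\ \hgt(\mu-\lambda)=n}
\dim\Ext^i_G(\Delta(\lambda),\Delta(\mu))\leq
\dim H_i(U_r,\nabla(\mu))_{n-\hgt\mu}.$$
\end{lemma}
\pf The Hochschild complex computing the last term of (\ref{toU}) is dual
to the $\lambda$-weight space of the bar complex
$\Dist(U)^{\otimes\bullet}\otimes\nabla(\mu)$. This weight space involves
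only elements of $\Dist(U)$ of degree at most $n$, and these lie in $D_r$.
\qed

The PBW filtration of $D_r$ has as associated graded algebra the truncated
polynomial algebra on the $f_\alpha^{(p^j)}$ with $j<r$. The resulting
spectral sequence (compare \cite[I, Chapter 9]{Ja}) shows that
\begin{equation}\label{trivrange}
H_i(U_r,k)\ \text{ lies in degrees between }\ 0\ \text{ and }\ i(h-1)p^r.
\end{equation}

We will need a way of handling infinite filtrations. Say that a graded
$D_r$-module $M$ is \emph{assembled from} a family of modules $M_j$ if, for
every finite set of degrees, $M$ has a finite filtration in which each
factor is either one of the $M_j$ (no index being used twice) or is zero
in those degrees. As $k$ has a resolution by finitely generated graded
free modules, we then have
\begin{equation}\label{assemble}
H_i(U_r,M)\preceq\bigoplus_jH_i(U_r,M_j).
\end{equation}

\section{Local data}\label{local}

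Throughout, $q$ will denote $p^r$. Fix $w\in W$ and $\mu\in X(T)$, and set
$$R'=\{\alpha\in R^+\mid w^{-1}\alpha<0\},\qquad R''=R^+\setminus R',
\qquad d=|R''|=N-\ell(w).$$
Let $U'=U\cap wU^+w^{-1}$, the subgroup of $U$ with roots $-R'$. The fixed
point $wB$ of $G/B$ has the open neighbourhood $V_w=wU^+B/B$. This
contains the cell $\Sigma_w=U^+wB/B$, and the action map
$U'\times\Sigma_w\to V_w$ is an isomorphism. Take the usual root
coordinates $x_\alpha$ ($\alpha\in R'$) on $U'$ and $y_\beta$
($\beta\in R''$) on $\Sigma_w$, of degrees $-\hgt\alpha$ and $\hgt\beta$
respectively. Then
$$\Gamma(V_w,\cL(\mu))=k[x,y]\,\sigma$$
where $\sigma$ is a $U'$-invariant section of weight $w\mu$. This is a
graded $\Dist(U)$-module, on which $D_r$ commutes with multiplication by
$q$th powers of functions. Hence for $r\geq0$ we have graded $D_r$-modules
$$S_r=k[x,y]\,\sigma/(x_\alpha^q)_{\alpha\in R'},\qquad
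Z_r=S_r/(y_\beta^q)_{\beta\in R''},\qquad S_r^-=H^d_{(y^q)}(S_r).$$
The last of these is the top local cohomology module, which has a basis
like that of $S_r$ but with every $y_\beta$ raised to a negative power. We
write $Z_r^w(\mu)$ for $Z_r$ when necessary; it is a twisted baby Verma
module.

Abbreviate $\prod_{\alpha\in R'}x_\alpha^a$ to $x^a$. The vector
$x^{q-1}\sigma$ has weight
$$\tau(w)=w\mu+(q-1)(\rho-w\rho).$$
\emph{We shift the gradings of all three modules by the same amount, so
that this vector has degree zero.}

\begin{lemma}\label{basic}
\begin{enumerate}
\item[(i)] The three modules depend only on the class of $\mu$ modulo
$qX(T)$.
\item[(ii)] $S_r$ lies in degrees $\geq0$, $Z_r$ in degrees between $0$ and
$N(h-1)q$, and $S_0^-$ in degrees $\leq0$.
\item[(iii)] Each of the three is free over $\Dist(U'_r)$ on the subspace of
multiples of $x^{q-1}$.
\item[(iv)] For $r\geq1$, multiplication by $x^{q-q/p}$ gives embeddings
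$S_{r-1}\to S_r$ and $S_{r-1}^-\to S_r^-$ of graded $D_{r-1}$-modules.
\end{enumerate}
\end{lemma}
\pf Part (i) holds because $\cL(q\nu)=\cL(\nu)^{\otimes q}$ has a
homogeneous $D_r$-invariant generator over $V_w$. Parts (ii) and (iv) are
clear from the monomial bases. For (iii), note that $U'$ acts only on the
variables $x_\alpha$, and that $k[x]/(x_\alpha^q)=k[U'_r]$ is free of rank
one over $\Dist(U'_r)$ \cite[I, Chapter 8]{Ja}. It is therefore generated
by its vector of least degree, which is $x^{q-1}$.\qed

We next define a variant of homology, depending on $w$, which lies between
that of $U_{r-1}$ and that of $U_r$. (The idea of working between two
Frobenius kernels also underlies the higher enveloping algebras studied in
\cite{We}.) Let $\fu$ be the Lie algebra of $U$, and let $\fu'$ and $\fu''$
be the subalgebras spanned by the $f_\alpha$ with $\alpha$ in $R'$ and
$R''$. The $f_\alpha^p$ are central in the enveloping algebra
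$\mathcal U(\fu)$, and the quotient by all of them is $D_1$. Put
$$A=\mathcal U(\fu)/(f_\alpha^p)_{\alpha\in R'}.$$
Both $A$ and its quotient $D_1$ contain $A'=\Dist(U_1')$.

For $r\geq1$ the $(r-1)$st power of the Frobenius morphism induces a
surjection $D_r\to D_1$, which identifies $D_1$ with
$k\otimes_{D_{r-1}}D_r$. This is graded if the degrees in $D_1$ and $A$ are
multiplied by $p^{r-1}$, as we do here. For a bounded complex $M$ of graded
$D_r$-modules let $\cC(M)=D_1\otimes^L_{D_r}M$. This complex of
$D_1$-modules has homology $H_*(U_{r-1},M)$, and
$H_i(U_r,M)=\Tor_i^{D_1}(k,\cC(M))$.

\begin{definition}
For $r\geq1$ we set $H_i\sh(U_r,M)=\Tor_i^{A}(k,\cC(M))$.
\end{definition}

Let $\Lambda_j=\Lambda^j(\fu'')^{[r]}$. It has dimension
$\binom dj\leq N^j$, and lies in degrees between $0$ and $j(h-1)q$.

\begin{lemma}\label{compare}
For every graded $D_r$-module $M$ we have
\begin{align}
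H_i\sh(U_r,M)&\preceq\bigoplus_{j\geq0}\Lambda_j\otimes H_{i-j}(U_r,M),
\label{cmp1}\\
H_i(U_r,M)&\preceq H_i\sh(U_r,M)\oplus
\bigoplus_{j\geq1}\Lambda_j\otimes H_{i-j-1}(U_r,M).\label{cmp2}
\end{align}
\end{lemma}
\pf By the PBW theorem $D_1$ is the quotient of $A$ by the central regular
sequence $(f_\beta^p)_{\beta\in R''}$. The Koszul complex shows that
$\Tor_j^A(k,D_1)\cong\Lambda_j$, with trivial action of $D_1$. So the
change of rings spectral sequence has the form
$$E^2_{a,j}=\Lambda_j\otimes H_a(U_r,M)\ \Longrightarrow\ H\sh_{a+j}(U_r,M).$$
This gives (\ref{cmp1}). For (\ref{cmp2}), observe that the differentials
leaving position $(i,0)$ end in the positions $(i-j-1,j)$ with $j\geq1$.\qed

It follows from (\ref{cmp1}) that (\ref{assemble}) also holds for $H\sh$.
Combining (\ref{trivrange}), Lemma \ref{basic}(ii) and (\ref{cmp1}), we see
that for every $v\in W$
\begin{equation}\label{Zrange}
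\begin{gathered}
H_j(U_r,Z_r^v(\mu))\ \text{ and }\ H_j\sh(U_r,Z_r^v(\mu))\\
\text{lie in degrees between }\ 0\ \text{ and }\ (j+N)(h-1)q.
\end{gathered}
\end{equation}

\section{Overall strategy}\label{strategy}

Our main result bounds not only a single $\Ext$-space, but the sum of those
belonging to all weights of a given height.

\begin{theorem}\label{main}
For every prime $p$, every $\mu\in X^+$ and all integers $i,n\geq0$,
$$\sum_{\substack{\lambda\in X^+\\ \hgt(\mu-\lambda)=n}}
\dim\Ext^i_G(\Delta(\lambda),\Delta(\mu))\leq
|W|\,\bigl(20Nh^2(i+N^2+3N)\bigr)^{N(N+1)}\,(5Nh)^i.$$
In particular there is a constant $c$, depending only on $R$, such that
$$\dim\Ext^i_G(\Delta(\lambda),\Delta(\mu))\leq c^{\,i+1}$$
for all $p$ and $i$ and all $\lambda,\mu\in X^+$.
\end{theorem}

In the other direction we will prove

\begin{theorem}\label{sharp}
Let $p$ be any prime, and let $G$ be simply connected.
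\begin{enumerate}
\item[(i)] If the Dynkin diagram contains a path with $2s+1$ vertices then
there exist $\lambda,\mu\in X^+$ with
$\dim\Hom_G(\Delta(\lambda),\Delta(\mu))\geq2^s$.
\item[(ii)] If $R$ has a component of type $G_2$ then there exist
$\lambda,\mu\in X^+$ with $\dim\Hom_G(\Delta(\lambda),\Delta(\mu))\geq2$.
\end{enumerate}
\end{theorem}

Theorem \ref{main} will follow from a bound on $H_i(U_r,Z_r^w(\mu))_n$
which is independent of $p$, $r$, $\mu$ and $n$. We obtain this by
descending induction on $\ell(w)$, starting from the longest element, for
which $Z_r^w(\mu)$ is free. It is enough to treat $S_r$ in place of $Z_r$,
in degrees $n$ up to a fixed multiple of $p^r$.

There are two cases. If $n$ is at most a fixed multiple of $p^{r-1}$ then we
replace $r$ by $r-1$. This does not increase the bound, apart from terms of
lower homological degree. If $n$ is larger then we compactify the cell
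$\Sigma_w$. This expresses $S_r$ in terms of $S_r^-$ and of the modules
$Z_r^v(\mu)$ with $\ell(v)>\ell(w)$. The latter are controlled by
induction, and $S_r^-$ contributes nothing to $H\sh$ in so high a degree.
It is the use of $H\sh$ in this second case that makes the bound
independent of $p$.

\section{Bounding homology I: changing the Frobenius kernel}\label{descent}

We keep $w$ and $\mu$ fixed. Let $E_a$ be $\Tor_a(k,k)$ for the truncated
polynomial algebra $k[f_\beta]/(f_\beta^p)$ on the variables $f_\beta$ with
$\beta\in R''$. Then $E_0=k$, and
\begin{equation}\label{Erange}
\dim E_a\leq N^a,\qquad
E_a\ \text{ lies in degrees between }\ a\ \text{ and }\ a(h-1)p.
\end{equation}
Indeed for one variable $\Tor_a$ is one-dimensional, of degree
$bp\hgt\beta$ if $a=2b$ and $(bp+1)\hgt\beta$ if $a=2b+1$. The next lemma is
a form of May's spectral sequence \cite{Ma}.

\begin{lemma}\label{may}
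If a graded $D_1$-module $M$ is free over $A'$ on a graded subspace $M'$
then
$$\Tor_a^{D_1}(k,M)\preceq E_a\otimes M'\quad\text{and}\quad
\Tor_a^{A}(k,M)\preceq\Lambda^a(\fu'')\otimes M'.$$
\end{lemma}
\pf Filter $A$ and $D_1$ by giving $f_\alpha$ filtration degree $1$ for
$\alpha\in R'$ and $pN$ for $\alpha\in R''$. As $\fu'$ is a subalgebra, the
associated graded algebras are commutative. By the PBW theorem they are
$$\gr A'\otimes k[f_\beta]_{\beta\in R''}\quad\text{and}\quad
\gr A'\otimes k[f_\beta]_{\beta\in R''}/(f_\beta^p).$$
Put $F_jM=(F_jA')M'$. Then $F_jM=M$ for $j\geq pN-1$. Hence $M$ is a
filtered module, and $\gr M=\gr A'\otimes M'$ with every $f_\beta$ for
$\beta\in R''$ acting as zero. The $\Tor$-groups of $\gr M$ over the two
graded algebras are thus $\Lambda^a(\fu'')\otimes M'$ and $E_a\otimes M'$.
Now use the spectral sequence of the filtered bar complex.\qed

\begin{proposition}\label{down}
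Let $M_r$ denote either $S_r$ for all $r$, or $S_r^-$ for all $r$. For
$r\geq1$,
\begin{align}
H_i(U_r,M_r)&\preceq\bigoplus_{a\geq0}
E_a^{[r-1]}\otimes H_{i-a}(U_{r-1},M_{r-1}),\label{down1}\\
H_i\sh(U_r,M_r)&\preceq\bigoplus_{a\geq0}
\Lambda^a(\fu'')^{[r-1]}\otimes H_{i-a}(U_{r-1},M_{r-1}).\label{down2}
\end{align}
\end{proposition}
\pf Let $K=U'_rU_{r-1}$, a subgroup scheme of $U_r$ with
$K/U_{r-1}\cong U'_1$. The embedding in Lemma \ref{basic}(iv) induces a map
$$\Dist(K)\otimes_{D_{r-1}}M_{r-1}\longrightarrow M_r.$$
By the PBW theorem the source equals
$\Dist(U'_r)\otimes_{\Dist(U'_{r-1})}M_{r-1}$. The embedding matches up the
generating subspaces in Lemma \ref{basic}(iii), so our map is bijective.
Inducing a free resolution of $M_{r-1}$ to $K$, and taking
$U_{r-1}$-coinvariants, we deduce that
$$H_b(U_{r-1},M_r)\cong A'\otimes H_b(U_{r-1},M_{r-1})$$
as $A'$-modules. So Lemma \ref{may} applies to each homology module of
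$\cC(M_r)$. The result follows from the spectral sequences
$\Tor_a(k,H_b(\cC(M_r)))\Rightarrow\Tor_{a+b}(k,\cC(M_r))$ over $D_1$ and
over $A$.\qed

\begin{corollary}\label{vanish}
For $r\geq1$ we have $H_i\sh(U_r,S_r^-)_n=0$ whenever $n>i(h-1)p^{r-1}$.
\end{corollary}
\pf The module $S_0^-$ lies in degrees $\leq0$. By (\ref{Erange}),
(\ref{down1}) and induction on $r$, the space $H_i(U_r,S_r^-)$ lies in
degrees $\leq i(h-1)p^r$. Insert this, with $r-1$ for $r$, in
(\ref{down2}).\qed

\section{Bounding homology II: changing the fixed point}\label{fixed}

Let $Y$ be a smooth projective $T$-variety of dimension $e$ with finitely
many fixed points, at which all tangent weights are roots. The cocharacter
$2\rho^\vee$ then has the same fixed points as $T$. By Bia{\l}ynicki-Birula
\cite{BB1,BB2}, $Y$ is the disjoint union of the sets $Y_z^+$ of points
tending to a fixed point $z$ under $2\rho^\vee(t)$ as $t\to0$. Each such
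\emph{cell} is a locally closed affine space, whose tangent weights at $z$
are the positive ones. Further, there is a chain of closed subsets of $Y$
whose successive differences are the cells. Letting $t\to\infty$ gives
cells $Y_z^-$ with the same properties, belonging to the negative tangent
weights. We write $c^\pm(z)$ for the codimension of $Y_z^\pm$.

Let $\pi:Y\to G/B$ be a $T$-equivariant morphism, let $F$ be the Frobenius
endomorphism of $G/B$, and consider the vector bundle
$$\cZ=\pi^*F^r_*\cL(\mu).$$
The algebra $D_r$ acts on it $\mathcal O_Y$-linearly. Its sections over a
$T$-stable open set are graded, where the degrees of functions on $Y$ are
multiplied by $q$. If $z$ is a fixed point with $\pi(z)=vB$ then the fibre
of $\cZ$ at $z$ is $Z_r^v(\mu)\langle-\hgt\tau(v)\rangle$.

For $T$-stable locally closed subsets $Y'$, the local cohomology complexes
$R\Gamma_{Y'}(\cZ)$ and the usual exact triangles between them exist in the
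derived category of graded $D_r$-modules. To see this, recall that every
$T$-stable open subset of $Y$ is covered by $T$-stable affine open subsets
\cite{Su}. The corresponding \v Cech complexes consist of graded
$D_r$-modules, and we take cones of the restriction maps between them. Put
$$M_z^\pm=H^{c^\pm(z)}_{Y_z^\pm}(\cZ).$$

\begin{lemma}\label{cells}
Fix one of the two signs.
\begin{enumerate}
\item[(i)] If $Y'$ is a closed union of cells $Y_z^\pm$ then
$$H_i(U_r,R\Gamma_{Y'}(\cZ))\preceq
\bigoplus_{z\in Y'}H_{i+c^\pm(z)}(U_r,M_z^\pm),$$
and similarly for $H\sh$.
\item[(ii)] Suppose that $\pi(z)=vB$, and let $a_1,\dots,a_e\geq1$ be the
absolute values of the heights of the tangent weights at $z$. Then
$M_z^\pm$ is assembled from the modules
$$Z_r^v(\mu)\bigl\langle-\hgt\tau(v)\pm q(n_1a_1+\dots+n_ea_e)\bigr\rangle,$$
where $n_j\geq0$ if the $j$th direction is tangent to $Y_z^\pm$ and
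$n_j\geq1$ if it is normal.
\end{enumerate}
\end{lemma}
\pf This is the standard description of local cohomology along a cell
(compare \cite{Ke}). Let the cell have codimension $c$, ideal sheaf
$\mathcal I$ and normal bundle $\cN$. As the cell is smooth, the local
cohomology sheaves of $\cZ$ along it vanish except in degree $c$. The
remaining sheaf is the union of the annihilators of the powers of
$\mathcal I$, and the successive quotients are the vector bundles
$$\cZ|_{Y_z^\pm}\otimes\Lambda^c\cN\otimes(S^a\cN^*)^*\qquad(a\geq0).$$
The cell is affine, so $R\Gamma_{Y_z^\pm}(\cZ)$ is just $M_z^\pm$ in
cohomological degree $c$. Intersecting $Y'$ with the chain of closed
subsets above now gives (i).

For (ii), filter the sections of each of these bundles by the powers of the
maximal ideal of $z$. The factors are copies of the fibre of $\cZ$,
multiplied by monomials in the coordinates on the cell and in the normal
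vectors, with each normal vector occurring at least once. These coordinates
and vectors have degrees $\pm qa_j$, all with the chosen sign. This gives
the stated list, and shows that only finitely many factors meet any given
degree.\qed

Fix an integer $m\geq0$, which will bound all homological degrees in use,
and set
$$C=(m+N)h,\qquad Q=(m+3N)h.$$

\begin{proposition}\label{high}
Let $r\geq1$ and $i+d\leq m$. Suppose that
$\dim H_j(U_r,Z_r^v(\nu))_{n'}\leq b$ for all $\nu$ and $n'$, all
$j\leq i+d$, and all $v$ with $\ell(v)>\ell(w)$. Then
$$\dim H_i\sh(U_r,S_r)_n\leq2(4Q)^d\,b\qquad\text{for }\ Cp^{r-1}<n\leq Cp^r.$$
\end{proposition}
\pf By Lemma \ref{basic}(i) we may assume that
$0\leq\langle\mu,\alpha^\vee\rangle<q$ for all simple $\alpha$. Then
$\eta=(q-1)\rho-\mu$ is dominant, and $\tau(v)=(q-1)\rho-v\eta$. As
$|\hgt v\eta|\leq\hgt\eta\leq q\hgt\rho$, the numbers
$s_v=\hgt\tau(w)-\hgt\tau(v)$ satisfy
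\begin{equation}\label{shift}
|s_v|\leq q\hgt(2\rho)\leq N(h-1)q.
\end{equation}

Let $\pi:Y\to\overline{\Sigma_w}$ be a Bott--Samelson resolution
\cite[2.2]{BK}. It has dimension $d$ and $2^d$ fixed points, at which the
tangent weights are roots. The map $\pi$ is an isomorphism over
$\Sigma_w$, which we regard as an open subset of $Y$. Let $z_0$ be the
fixed point in $\Sigma_w$. Every other fixed point lies over some $vB$ with
$\ell(v)>\ell(w)$. The tangent weights at $z_0$ are the roots in $R''$, so
$Y_{z_0}^+=\Sigma_w$ and $Y_{z_0}^-=\{z_0\}$.

Shift the grading of $\cZ$ by $\hgt\tau(w)$. As $\Sigma_w$ is defined in
$V_w$ by the vanishing of the $x_\alpha$, we then have
$$R\Gamma(\Sigma_w,\cZ)=S_r\qquad\text{and}\qquad M_{z_0}^-=S_r^-.$$
Consider the exact triangle
$$R\Gamma_{Y\setminus\Sigma_w}(\cZ)\longrightarrow R\Gamma(Y,\cZ)
\longrightarrow S_r\longrightarrow.$$
We apply Lemma \ref{cells}(i) to the first term using the cells $Y_z^+$,
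and to the second using the cells $Y_z^-$. This gives
$$H_i\sh(U_r,S_r)\preceq H\sh_{i+d}(U_r,S_r^-)\oplus\bigoplus_{z\neq z_0}
\Bigl(H\sh_{i+c^-(z)}(U_r,M_z^-)\oplus H\sh_{i-1+c^+(z)}(U_r,M_z^+)\Bigr).$$
The first summand vanishes in degree $n$ by Corollary \ref{vanish}, since
$n>Cp^{r-1}$ and $C\geq(i+d)(h-1)$.

There are fewer than $2^{d+1}$ other summands, each of the form
$H_j\sh(U_r,M_z^\pm)$ with $j\leq i+d\leq m$. By Lemma \ref{cells}(ii) the
module $M_z^\pm$ is assembled from modules $Z_r^v(\mu)\langle s_v+qa\rangle$
with $\ell(v)>\ell(w)$ and $a=\pm(n_1a_1+\dots+n_da_d)$. By (\ref{Zrange}),
such a module can contribute in degree $n$ only if
$$0\leq n-s_v-qa\leq(m+N)(h-1)q.$$
As $0\leq n\leq Cq$, it follows from (\ref{shift}) that $|a|<Q$. So at most
$Q^d$ of the modules contribute. By (\ref{cmp1}) and the hypothesis, each
contributes at most $2^db$.\qed

\section{Dimensions of Ext-spaces}\label{dims}

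We keep $m$, $C$ and $Q$ as above, and put
$$\kappa=5Nh,\qquad\Theta=(4\kappa Q)^{N+1}.$$

\begin{theorem}\label{baby}
Let $w\in W$ and $d=N-\ell(w)$, and suppose that $i+dN\leq m$. Then for all
$p$, $\mu$ and $n$, and all $r\geq1$,
$$\dim H_i(U_r,Z_r^w(\mu))_n\leq\Theta^d\kappa^i.$$
\end{theorem}
\pf We use induction on $d$. If $d=0$ then $U'=U$, and $Z_r$ is free of rank
one over $D_r$ by Lemma \ref{basic}(iii). So let $d\geq1$. If $j\leq i+d$
then $j+(d-1)N\leq m$, and so we may take $b=\Theta^{d-1}\kappa^{i+d}$ in
Proposition \ref{high}. Setting $P=2(4\kappa Q)^N\Theta^{d-1}$, we obtain
\begin{equation}\label{sharpbound}
\dim H_i\sh(U_r,S_r)_n\leq P\kappa^i\qquad\text{for }\ Cp^{r-1}<n\leq Cp^r.
\end{equation}

Put $P'=2(1+C)P$ and $\phi(t)=1/(1+t)$. We claim that
\begin{equation}\label{claim}
\dim H_i(U_r,S_r)_n\leq P'\kappa^i\phi(n/p^r)
\end{equation}
whenever $i+dN\leq m$, $r\geq0$ and $0\leq n\leq Cp^r$. Recall that the
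left-hand side is zero for $n<0$. We will use two elementary facts. First,
$1+a(h-1)\leq h^a$ for integers $a\geq0$, and hence
\begin{equation}\label{phi}
\phi(t')\leq h^a\phi(t)\qquad\text{if }\ t,t'\geq0\ \text{ and }\ t'\geq t-a(h-1).
\end{equation}
Second, by the choice of $\kappa$,
\begin{equation}\label{quarter}
\sum_{a\geq1}N^ah^a\kappa^{-a}=\tfrac14.
\end{equation}

We prove (\ref{claim}) by induction on $r$, and for fixed $r$ by induction
on $i$. For $r=0$ only $i=0$ matters, and
$\dim k[y]_n\leq(1+C)^d\leq P\leq P'\phi(n)$. Now let $r\geq1$ and
$t=n/p^r$.

\noindent{\bf Case (i): $n<p^{r-1}$.} By (\ref{Erange}) only the term $a=0$
of (\ref{down1}) contributes. By induction it has dimension at most
$P'\kappa^i\phi(pt)\leq P'\kappa^i\phi(t)$.

\noindent{\bf Case (ii): $p^{r-1}\leq n\leq Cp^{r-1}$.} We use
(\ref{down1}) again. Now $pt\geq1$ and $p\geq2$, so
$\phi(pt)\leq\frac34\phi(t)$. Thus the term $a=0$ contributes at most
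$\frac34P'\kappa^i\phi(t)$. For $a\geq1$ we have a sum of at most $N^a$
spaces $H_{i-a}(U_{r-1},S_{r-1})_{n'}$, where $n-a(h-1)p^r\leq n'\leq n$ and
we may assume that $n'\geq0$. As $n'/p^{r-1}\geq n'/p^r\geq t-a(h-1)$,
induction and (\ref{phi}) bound the dimension of each of these by
$P'\kappa^{i-a}h^a\phi(t)$. By (\ref{quarter}) the terms with $a\geq1$
together contribute at most $\frac14P'\kappa^i\phi(t)$, as required.

\noindent{\bf Case (iii): $Cp^{r-1}<n\leq Cp^r$.} Here we use (\ref{cmp2}).
By (\ref{sharpbound}) its first term contributes at most
$P\kappa^i\leq\frac12P'\kappa^i\phi(t)$. The term indexed by $j\geq1$ is a
sum of at most $N^j$ spaces $H_{i-j-1}(U_r,S_r)_{n'}$ with
$n-j(h-1)p^r\leq n'\leq n$. By induction on $i$, together with (\ref{phi})
and (\ref{quarter}), these contribute at most $\frac14P'\kappa^i\phi(t)$ in
all. This proves (\ref{claim}).

It remains to pass from $S_r$ to $Z_r$. By (\ref{Zrange}) we may assume
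that $n\leq Cq$. The Koszul complex on the $y_\beta^q$ is a resolution of
$Z_r$ by graded $D_r$-modules. Its $a$th term is a sum of $\binom da$
copies of $S_r$, each with a non-negative shift. Hence by (\ref{claim})
$$\dim H_i(U_r,Z_r)_n\leq P'\kappa^i(1+\kappa^{-1})^d\leq2P'\kappa^i
=8(1+C)(4\kappa Q)^N\Theta^{d-1}\kappa^i.$$
As $8(1+C)\leq4\kappa Q$, this is at most $\Theta^d\kappa^i$.\qed

\noindent\textbf{Proof of Theorem \ref{main}:} Choose $r\geq1$ with $q>n$.
We apply Lemma \ref{cells} with $Y=G/B$ and $\pi$ the identity. Then
$R\Gamma(Y,\cZ)=\nabla(\mu)$ by Kempf's vanishing theorem, and the cells
$Y_z^+$ are the $\Sigma_w$, of codimension $\ell(w)$. Therefore
$$H_i(U_r,\nabla(\mu))\preceq\bigoplus_{w\in W}H_{i+\ell(w)}(U_r,M_{wB}^+).$$
The normal weights to $\Sigma_w$ at $wB$ add up to $w\rho-\rho$. So among
the modules from which $M_{wB}^+$ is assembled, the one with least shift is
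$Z_r^w(\mu)$ shifted by
$$-\hgt\tau(w)+q\hgt(\rho-w\rho)=-\hgt\bigl(w(\mu+\rho)-\rho\bigr)\geq-\hgt\mu.$$
All the others are shifted by at least $q$ more, and so have no homology in
degree $n-\hgt\mu$.

Now take $m=i+N^2$, so that $i+\ell(w)+(N-\ell(w))N\leq m$ for every $w$. By
Lemma \ref{reduce} and Theorem \ref{baby}, the sum in Theorem \ref{main} is
at most
$$\sum_{w\in W}\Theta^{N-\ell(w)}\kappa^{i+\ell(w)}\leq|W|\,\Theta^N\kappa^i.$$
This is the stated bound, as $4\kappa Q=20Nh^2(i+N^2+3N)$. It is a
polynomial in $i$ multiplied by $\kappa^i$, which gives the final
assertion.\qed

\begin{remark}
For no $G$ and no $p$ can the bound be made subexponential in $i$. By
\cite{EHP}, for each $p$ the maximum over $a$ of
$\dim\Ext^i_{\SL_2}(\Delta(0),\Delta(a))$ grows at least exponentially with
$i$. A theorem of Donkin (see \cite[(4.3) Corollary]{Er}) says that if
$\mu-\lambda$ lies in the root lattice of a standard Levi subgroup then
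$\Ext^i_G(\Delta(\lambda),\Delta(\mu))$ may be computed in that subgroup.
So these spaces all occur for $G$. We make no claim that the constants in
Theorem \ref{main} are optimal.
\end{remark}

\section{Examples}\label{examples}

In this section we prove Theorem \ref{sharp}. Write $\alpha_j$ for the
simple roots, $\varpi_j$ for the fundamental weights, and $e_j^{(t)}$ and
$f_j^{(t)}$ for the divided powers of the Chevalley generators. Let
$M(\mu)$ be the Verma module for $\Dist(G)$, which is free over $\Dist(U)$
on a vector $v$ of weight $\mu$. A weight vector is \emph{primitive} if it
is killed by all $e_j^{(t)}$ with $t>0$.

Let $\delta=\sum\delta_j\alpha_j$, and suppose that
$\langle\mu,\alpha_j^\vee\rangle\geq\delta_j\geq0$ for all $j$. Then
$\mu-\delta$ has the same multiplicity in $\Delta(\mu)$ as in $M(\mu)$, as
one sees in characteristic zero. So the surjection $M(\mu)\to\Delta(\mu)$
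is bijective on this weight space. By the universal property of Weyl
modules \cite[II, 2.13]{Ja}, linearly independent primitive vectors of
weight $\mu-\delta$ in $M(\mu)$ give linearly independent maps
$\Delta(\mu-\delta)\to\Delta(\mu)$. Below we impose only congruences on
$\mu$, so we may always take $\mu$ this large.

The following is the simple root case of the constructions in
\cite{CPay,Fr}.

\begin{lemma}\label{step}
Let $u$ have weight $\nu$ and be killed by all $e_j^{(t)}$ with $t>0$, for
some fixed $j$. If $0\leq n<p^r$ and
$\langle\nu+\rho,\alpha_j^\vee\rangle\equiv n\pmod{p^r}$ then $f_j^{(n)}u$
is also killed by these elements. If $u$ is primitive then so is
$f_j^{(n)}u$.
\end{lemma}
\pf For $1\leq t\leq n$ we have
\begin{equation}\label{sl2}
e_j^{(t)}f_j^{(n)}u=\binom{\langle\nu,\alpha_j^\vee\rangle-n+t}{t}f_j^{(n-t)}u,
\end{equation}
and the coefficient is congruent to $\binom{t-1}{t}=0$ modulo $p$. For the
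last part, $f_j^{(n)}$ commutes with $e_l^{(t)}$ when $l\neq j$.\qed

To prove independence we pair $\Dist(U)$ with $k[U]$. Let
$u_j(t)=\sum_nt^nf_j^{(n)}$ be the simple root subgroups of $U$. The value
of $f_{j_1}^{(n_1)}\cdots f_{j_l}^{(n_l)}$ on $\psi\in k[U]$ is the
coefficient of $t_1^{n_1}\cdots t_l^{n_l}$ in
$\psi(u_{j_1}(t_1)\cdots u_{j_l}(t_l))$. Let $\chi_j\in k[U]$ be the
additive character which takes the value $t$ on $u_j(t)$ and vanishes on
the other root subgroups.

\noindent\textbf{Proof of Theorem \ref{sharp}(i):} Number the path
$\alpha_0,\alpha_1,\dots,\alpha_{2s}$. Choose positive integers
$n_0,n_2,\dots,n_{2s}$ such that for each odd $j$
$$n_{j-1}\langle\alpha_{j-1},\alpha_j^\vee\rangle
=n_{j+1}\langle\alpha_{j+1},\alpha_j^\vee\rangle,$$
and call this common value $-c_j$. Let $q$ be a power of $p$ greater than
all of these $n_j$, and put $n_j=q$ for odd $j$. Choose $\mu$ with
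$$\langle\mu+\rho,\alpha_j^\vee\rangle\equiv
\begin{cases}n_j\pmod q&\text{for $j$ even,}\\
q-c_j\pmod{pq}&\text{for $j$ odd.}\end{cases}$$

For each odd $j$ select one of its two neighbours on the path. For each of
the $2^s$ selections, order the vertices so that every odd $j$ comes after
its selected neighbour and before its other neighbour. This is possible
because a path has no cycles. Apply the operators $f_j^{(n_j)}$ to $v$ in
this order.

Lemma \ref{step} applies at every stage. When an even $j$ is reached, the
pairing of the current weight with $\alpha_j^\vee$ has changed only by a
multiple of $q$. When an odd $j$ is reached, exactly one neighbour has been
used, so the pairing has increased by $c_j$. Thus we obtain $2^s$ primitive
vectors of weight $\mu-\sum n_j\alpha_j$.

For adjacent vertices $a$ and $b$, the weight $\varpi_a-\alpha_a-\alpha_b$
occurs in $\Delta(\varpi_a)$. Its weight space is spanned by $f_bf_av'$,
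where $v'$ is the highest weight vector. Let $\psi_{ab}(g)$ be the
coefficient of this vector in $gv'$. On a product of the $u_j(t_j)$ with
each index used once, $\psi_{ab}$ equals $t_at_b$ if $u_a$ acts before
$u_b$, and is zero otherwise. Given a selection, take for each odd $j$
whichever of $\psi_{j-1,j}$ and $\psi_{j,j-1}$ agrees with the
corresponding order. Multiply these $s$ functions together, and multiply
the result by
$$\chi_{2s}^{n_{2s}}\prod_{j<2s}\chi_j^{n_j-1}.$$
The function so obtained has value $1$ on the monomial belonging to the
given selection, and $0$ on the others. Hence our vectors are linearly
independent.\qed

\begin{example}\label{sl4}
Let $G=\SL_4(k)$, and write weights in terms of the fundamental weights.
For $\mu=(p,\,p^2+p-2,\,p)$ the two primitive vectors are
$f_2f_1^{(p)}f_0v$ and $f_0f_1^{(p)}f_2v$. So for every $p$ we have
$$\dim\Hom_G\bigl(\Delta(2p-2,\,p^2-p,\,2p-2),\ \Delta(p,\,p^2+p-2,\,p)\bigr)\geq2.$$
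\end{example}

\noindent\textbf{Proof of Theorem \ref{sharp}(ii):} We may assume that
$R=G_2$, with $\alpha_1$ short. In terms of the fundamental weights,
$\alpha_1=(2,-1)$ and $\alpha_2=(-3,2)$. Choose a power $q$ of $p$ and an
integer $c$ with $q/2\leq c<2q/3$, and take
$\mu+\rho\equiv(-3c,2c)\pmod{pq}$. Consider the vectors
$$v_1=f_1^{(3c)}f_2^{(2c)}v,\qquad
v_2=f_2^{(q-c)}f_1^{(q)}f_2^{(c)}f_1^{(3c-q)}f_2^{(2c-q)}v,$$
both of weight $\mu-c(3\alpha_1+2\alpha_2)$. (The exponents in $v_2$ were
chosen with the help of Littelmann's string cones \cite{Li}, but we will
argue directly.)

Two applications of Lemma \ref{step}, modulo $pq$, show that $v_1$ is
primitive. Three applications modulo $q$ show that
$u=f_2^{(c)}f_1^{(3c-q)}f_2^{(2c-q)}v$ is primitive. Here the
$\rho$-shifted weight passes modulo $q$ through
$$(-3c,2c),\quad(3c,-2c),\quad(-3c,c),\quad(0,-c).$$
Also $f_2^{(q-c)}u=0$, since $\binom qc\equiv0\pmod p$. By (\ref{sl2}) the
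vector $f_1^{(q)}u$ is killed by $e_1^{(t)}$ for all positive $t\neq q$, and
is sent by $e_1^{(q)}$ to a multiple of $u$. Hence all $e_1^{(t)}$ with
$t>0$ kill $v_2=f_2^{(q-c)}f_1^{(q)}u$. So do all $e_2^{(t)}$, by Lemma
\ref{step} applied to $f_1^{(q)}u$. Thus $v_2$ is primitive.

The function $\chi_1^{3c}\chi_2^{2c}$ has value $1$ on the monomial
defining $v_1$. On that defining $v_2$ its value is a multiple of
$\binom qc$, and so is zero. It is therefore enough to show that the second
monomial is non-zero, and by applying the antipode we may reverse the
order of its factors. So put
$$g=u_2(t_5)u_1(t_4)u_2(t_3)u_1(t_2)u_2(t_1).$$
Let $v'$ be the highest weight vector of the seven-dimensional module
$\Delta(\varpi_1)$. The vectors $f_1f_2f_1v'$ and $f_2f_1^{(2)}f_2f_1v'$ are
bases of their weight spaces, and their coefficients in $gv'$ are
$t_2t_3t_4$ and $t_2t_3t_4^2t_5$. Hence some function on $U$ takes at $g$
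the value
$$(t_1+t_3+t_5)^{q-c}(t_2+t_4)^{q-c}(t_2t_3t_4)^{q-c}(t_2t_3t_4^2t_5)^{2c-q}.$$
The lexicographically leading term of this polynomial is
$t_1^{q-c}t_2^qt_3^ct_4^{3c-q}t_5^{2c-q}$, with coefficient $1$. This
function is therefore non-zero on the reversed monomial.\qed

\begin{corollary}
Let $G$ be simple and simply connected, not of type $B_2$, and let $p$ be
any prime. All $\Hom$-spaces between Weyl modules for $G$ are at most
one-dimensional if and only if $G$ is $\SL_2(k)$ or $\SL_3(k)$.
\end{corollary}
\pf The bound holds for these two groups by \cite{CE,CP,MS}. Every other
type under consideration either is $G_2$ or contains a path with three
vertices.\qed

In type $B_2$ the $\Hom$-spaces are bounded by Theorem \ref{main}, but we do
not know whether they can have dimension greater than one.

\section{Homomorphisms for the symmetric group}\label{sym}

For a partition $\lambda$ of $l$, let $S^\lambda$ be the corresponding
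Specht module for the symmetric group $\mathfrak S_l$ over $k$. If $p\geq3$
and $\lambda$ and $\mu$ are partitions of $l$ with at most $n$ parts, then a
theorem of Carter and Lusztig \cite[Theorem 3.7]{CL} gives
$$\Hom_{k\mathfrak S_l}(S^\mu,S^\lambda)\cong
\Hom_{\GL_n}(\Delta(\lambda),\Delta(\mu)).$$
For $\GL_n$ we have $N=\binom n2$ and $h=n$, and the Dynkin diagram is a
path with $n-1$ vertices. So Theorems \ref{main} and \ref{sharp} give

\begin{corollary}
Let $p\geq3$ and $n\geq2$, and put $N=\binom n2$. As $\lambda$ and $\mu$
range over all pairs of partitions of the same integer with at most $n$
parts, the dimension of $\Hom_{k\mathfrak S_l}(S^\mu,S^\lambda)$ is bounded.
Its maximum lies between
$$2^{\lfloor n/2\rfloor-1}\qquad\text{and}\qquad
n!\,\bigl(20n^2N^2(N+3)\bigr)^{N(N+1)}.$$
\end{corollary}

\begin{example}
By Example \ref{sl4}, for every odd $p$ the partitions
$$\mu=(p^2+3p-2,\ p^2+2p-2,\ p),\qquad
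\lambda=(p^2+3p-3,\ p^2+p-1,\ 2p-1,\ 1)$$
give a $\Hom$-space of dimension at least two. For $p=3$ they are
$(16,13,3)$ and $(15,11,5,1)$. By \cite{CP} there is no such example in
which both partitions have at most three parts.
\end{example}

\end{document}
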